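\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\TT}{\mathbb T}
\newcommand{\D}{\partial}\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\mathrm{Re}\,}\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\cU}{\mathcal U}\newcommand{\cS}{\mathcal S}\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cN}{\mathcal N}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}
\newcommand{\sK}{\mathsf K}\newcommand{\sG}{\mathsf G}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{ass}[theo]{Assumption}
\newtheorem{cexam}[theo]{Counterexample}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{Failure of the Inviscid Limit for Strictly Stable Viscosities\\
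and Systems with Variable Multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the strict stability condition of Majda and Pego does not imply the convergence of viscous solutions to a smooth solution of a hyperbolic system. In every dimension $d\ge2$ we give an explicit system of conservation laws, with a convex entropy and a constant viscosity that is strictly stable at every state, and small smooth data for which the viscous solutions grow like $\exp(ct\eps^{-1/3})$. The mechanism is the viscous coupling of crossing modes, found for boundary problems by Gu\`es, M\'etivier, Williams and Zumbrun. The result is sharp: strict stability excludes any faster linear growth, and it does imply the inviscid limit for Gevrey solutions of index $s\le2$ (for a short time if $s=2$), whereas the counterexample has every index $s>2$. As an application, we exhibit a difference scheme for a symmetric hyperbolic system which is dissipative and stable for all frozen coefficients, but diverges.
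\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the first step in the small viscosity analysis of conservation laws: the approximation of a \emph{smooth} solution, in the absence of shocks and boundaries. Consider on the torus $\TT^d=(\RR/2\pi\mathbb Z)^d$ the system
\begin{equation}\label{visc}
\D_tU+\sum_{j=1}^d\D_jf_j(U)=\eps\sum_{j,k=1}^dB_{jk}\D_j\D_kU ,
\end{equation}
which is symmetrizable hyperbolic for $\eps=0$. One asks for which viscosities the solutions $U^\eps$ converge to the inviscid solution $U^0$ with the same data, as long as $U^0$ is smooth. Parabolicity is not enough. Majda and Pego \cite{MP} singled out the \emph{strictly stable} viscosities. For these, the linearization at each constant state is well posed in $L^2$ uniformly in $\eps$, and remains so when the $B_{jk}$ are perturbed. This condition, or its analogue for partial viscosities, is a standard hypothesis in the theory of viscous shocks and boundary layers.

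To pass from constant states to variable solutions, the known results add a structural assumption. One possibility is that the viscosity dissipates the entropy, so that the energy method applies \cite{Kaw}. The other is that the characteristics are simple \cite{MP} or of constant multiplicity \cite{MZ}, so that smooth symmetrizers can be built. Similar supplementary assumptions occur for damped hyperbolic systems \cite{KOR,Sr}; see also \cite{RZ} for the gap between spectral conditions and energy estimates. To our knowledge it has remained open whether strict stability alone gives the inviscid limit. We prove that it does not, and we determine the regularity under which it does.

Our starting point is an idea of Gu\`es, M\'etivier, Williams and Zumbrun \cite[Section 6]{GMWZ}. Near a root where characteristics cross, a small viscosity is not a small perturbation. If frequencies are blown up at the root, so that the distance to the crossing is comparable to the viscous damping, one finds a model in which the viscosity couples the crossing modes at order one. In \cite{GMWZ} this coupling makes the stable subspace of a boundary value problem discontinuous, and destabilizes a boundary condition which is stable without viscosity.

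We apply this blow-up to the Cauchy problem. In our example the crossing occurs at $x=\xi=0$, where $(\xi,\eta)$ is dual to $(x,y)$, and the blown-up variable is essentially
\[
z=\frac{\eta x+i\xi}{\eps\eta^2}.
\]
Three features of the example account for the result.

$\bullet$ The model matrix is stable for every value of $z$. Some components are amplified by the viscosity, but they are always strongly coupled to damped ones.

$\bullet$ The real and imaginary parts of $z$ do not commute as operators. Their commutator has size $\eps^{-2}\eta^{-3}$, so freezing the coefficients is not justified when $\eta\approx\eps^{-2/3}$.

$\bullet$ At one such frequency the quantized coupling has a kernel, although its symbol is everywhere injective. This kernel is a wave trapped at the crossing. It escapes the damping and grows at the rate $\eps\eta^2\approx\eps^{-1/3}$.

\medskip
Let $G^s$ denote the Gevrey class of functions such that $|\D^\alpha U|\le C^{|\alpha|+1}\alpha!^s$. The results can be summarized as follows; precise statements are given in Section~2.

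\begin{theo}\label{th1}
Consider systems \eqref{visc} with analytic fluxes, a strictly convex entropy and a strictly stable viscosity.

i) For every $d\ge2$ there are such a system and small data, lying in $G^s$ for all $s>2$, with the following property. The solutions $U^0$ and $U^\eps$ are global and smooth, but for all small $t>0$ no subsequence of $U^\eps(t)$ converges, even in the sense of distributions.

ii) For every such system, an inviscid solution of class $G^s$ with $s<2$ is the limit of the viscous solutions on its whole interval of definition. If $s=2$, this holds for a short time.
\end{theo}

The same question is classical for difference schemes: does stability for all frozen coefficients imply stability? Dissipativity is the usual additional requirement \cite[Chapter 5]{RM}. For symmetric hyperbolic systems, Kreiss \cite{Kr} proved the stability of schemes which are dissipative of order $2r$ and accurate of order $2r-1$, provided that their coefficients are Hermitian and Lipschitz. Other results require strict hyperbolicity \cite{Pa}, or a contractive symbol \cite{LN}. In Section~6 we show that some such restriction is unavoidable.

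\begin{cexam}
There are a symmetric hyperbolic system with analytic coefficients and an explicit first order scheme for it, dissipative of order two and uniformly stable for frozen coefficients, which diverges for some $C^\infty$ data.
\end{cexam}

\begin{rem}
Several ingredients are borrowed. The insufficiency of frozen coefficient conditions for first order systems goes back to Kreiss and Strang, see \cite{St}. M\'etivier \cite{Me1,Me2} obtained such counterexamples from a harmonic oscillator located at a multiple root, and our trapped wave is of that type. In those examples the first order problem is itself ill posed; here the inviscid and the viscous problems are both well posed. The symmetrizer of Lemma~\ref{lemM} is a compensated energy in the sense of Kawashima \cite{Kaw}. Approximate solutions are compared with a bound on the propagator as in Grenier \cite{Gr}, and the Gevrey estimate follows the method of \cite{LO}. The index $2$ also appears in Kajitani's theorem on uniformly diagonalizable systems \cite{Kaj}.
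\end{rem}

\begin{rem}
The counterexample is not a physical model, and we do not claim that its size is minimal. We give no counterexample for $d=1$. The positive results hold for all $d\ge1$.
\end{rem}

\section{Strict stability: the main results}

\subsection{Structural assumptions}

We write $A_j=f_j'$, $A(U,\xi)=\sum\xi_jA_j(U)$, $B(\xi)=\sum\xi_j\xi_kB_{jk}$ and $B(\D)=\sum B_{jk}\D_j\D_k$. For a matrix $M$, $\re M=\frac12(M+M^*)$. The $L^2$ norm in space is denoted by $\|\cdot\|$.

\begin{ass}\label{ass}
\textup{(H0)} The $f_j$ are real analytic on a convex open set $\cU\subset\RR^n$, and the $B_{jk}$ are constant.

\textup{(H1)} There is a smooth entropy $\cS$ on $\cU$ such that $\cS''$ is positive definite. In particular the $\cS''A_j$ are symmetric.

\textup{(H2)} For each compact subset of $\cU$ there are $C_0,c_0>0$ such that, for $U$ in this subset, $\xi\in\RR^d$ and $t\ge0$,
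\begin{equation}\label{H2}
\big|\exp\big(-t(iA(U,\xi)+B(\xi))\big)\big|\le C_0e^{-c_0t|\xi|^2}.
\end{equation}
\end{ass}

\begin{rem}
By scaling, uniform well-posedness of the linearization at $U$ on $\RR^d$ means that the left side of \eqref{H2} is bounded. If this survives the subtraction of a small multiple of the Laplacian, \eqref{H2} holds. Conversely, \eqref{H2} survives small perturbations of the $B_{jk}$, by Duhamel's formula. Thus (H2) is strict stability, locally uniformly in $U$. It implies that \eqref{visc} is parabolic, and it implies the spectral condition (H4) of \cite{GMWZ}.
\end{rem}

\subsection{Main results}

\begin{theo}\label{thinst}
For every $d\ge2$ there is a system with $n=11$ satisfying Assumption~\ref{ass}, with $0\in\cU$, and there are initial data, arbitrarily small in $C^\infty(\TT^d)$ and lying in $G^s$ for all $s>2$, such that:

i) the solutions $U^\eps$, $\eps\ge0$, are smooth and take values in $\cU$ for all $t\ge0$;

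ii) there are $t_0,c>0$ such that for all $t\in(0,t_0]$ and $m\ge0$, if $\eps>0$ is small enough,
\[
\|U^\eps(t)\|_{H^{-m}}\ge\exp(ct\eps^{-1/3}).
\]
\end{theo}

The exponent $1/3$ is optimal. Consider the linear operator
\[
L=\D_t+\sum a_j(t,x)\D_j+b(t,x)-\eps B(\D).
\]

\begin{theo}\label{thmax}
Suppose that $b$ is bounded, that the $a_j$ are bounded and Lipschitz on $[0,T]\times\TT^d$, and that \eqref{H2} holds with $A(U,\xi)$ replaced by $\sum\xi_ja_j(t,x)$, uniformly in $(t,x)$. Then there are $C$ and $\gamma_0$, depending only on these bounds and on $B$, such that for $\eps\in(0,1]$, $\gamma\ge\gamma_0\eps^{-1/3}$ and smooth $Z$,
\begin{equation}\label{max}
\begin{aligned}
\sup_{t\le T}e^{-2\gamma t}\|Z\|^2+\int_0^Te^{-2\gamma t}&\big(\gamma\|Z\|^2+\eps\|\nabla Z\|^2\big)dt\\
&\le C\|Z(0)\|^2+\frac C\gamma\int_0^Te^{-2\gamma t}\|LZ\|^2dt .
\end{aligned}
\end{equation}
\end{theo}

\begin{theo}\label{thgev}
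Under Assumption~\ref{ass}, let $U^0\in C^1([0,T]\times\TT^d;\cU)$ be an inviscid solution such that $U^0(t)\in G^s$ uniformly in $t$. Let $k>\frac d2+1$ be an integer.

If $1\le s<2$, then for small $\eps$ the solution of \eqref{visc} with data $U^0(0)$ exists on $[0,T]$, and $\sup_t\|U^\eps-U^0\|_{H^k}\le C\eps$. If $s=2$, the same holds on some interval $[0,T']$ with $T'>0$ independent of $\eps$.
\end{theo}

A convergent sequence of distributions on $\TT^d$ is bounded in some $H^{-m}$. Hence Theorems~\ref{thinst} and~\ref{thgev} imply Theorem~\ref{th1}.

\section{A strictly stable system with a multiple root}

\subsection{The blown-up symbol}

Split $u=(p,q)\in\CC^2\times\CC^3$. With
\[
P_1=\begin{pmatrix}1&0\\0&1\\-1&0\end{pmatrix},\qquad
P_2=\begin{pmatrix}1&0\\0&1\\1&0\end{pmatrix},\qquad
P_3=\begin{pmatrix}0&0\\1&0\\0&1\end{pmatrix},
\]
define
\[
\sA=\begin{pmatrix}0&P_1^*\\P_1&0\end{pmatrix},\qquad
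\sK=\begin{pmatrix}0&iP_2^*\\-iP_2&0\end{pmatrix},\qquad
\sB=\begin{pmatrix}-I&12P_3^*\\-12P_3&3I\end{pmatrix}.
\]
The matrices $\sA$ and $\sK$ are Hermitian, and $\re\sB=\mathrm{diag}(-I,3I)$. For $z\in\CC$, let
\[
M(z)=i(\im z)\sA+i(\re z)\sK+\sB=\begin{pmatrix}-I&-Y^*\\Y&3I\end{pmatrix},
\qquad
Y=\begin{pmatrix}z&0\\-12&z\\\bar z&-12\end{pmatrix}.
\]

\begin{lem}\label{lemM}
For every $z\in\CC$ there is a Hermitian matrix $\Sigma(z)$ such that
\[
|\Sigma-I|\le\frac{6}{(|z|^2+144)^{1/2}}\le\frac12,\qquad \re(\Sigma M)\ge\Sigma .
\]
\end{lem}

\begin{proof}
Let $r=|z|^2$ and $\beta=144$. Then
\[
Y^*Y=\begin{pmatrix}2r+\beta&-24z\\-24\bar z&r+\beta\end{pmatrix}.
\]
The matrix $9Y^*Y-(r+\beta)I$ has positive diagonal entries, and its determinant is $136r^2-124r\beta+64\beta^2>0$. Hence the left inverse $Y^+=(Y^*Y)^{-1}Y^*$ satisfies $|Y^+|\le3(r+\beta)^{-1/2}$. Using $Y^+Y=I$, we compute that
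\[
\Sigma=\begin{pmatrix}I&2Y^+\\2Y^{+*}&I\end{pmatrix}
\quad\text{gives}\quad
\re(\Sigma M)=\begin{pmatrix}I&2Y^+\\2Y^{+*}&3I-2YY^+\end{pmatrix}.
\]
Since $YY^+$ is an orthogonal projector, the lemma follows.
\end{proof}

\subsection{The equations}

For small real $v$, let
\[
S(v)=(I-v\sK-v^2\sG)^{-1}=I+v\sK+O(v^2),\qquad
\sG=\begin{pmatrix}I&-P_3^*\\-P_3&I\end{pmatrix}.
\]
Note that $\sG\ge0$, because $P_3^*P_3=I$. The unknown is $U=(u,v)\in\CC^5\times\RR=\RR^{11}$, and the system is
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\D_tu+\D_x\big(\sA S(v)u\big)+\D_y\big(S(v)u\big)=\eps\big(\D_x^2u+\sB\,\D_y^2u\big),\\
&\D_tv=\eps\big(\D_x^2v+\D_y^2v\big).
\end{aligned}\right.
\end{equation}
The state space is $\cU=\CC^5\times(-\delta_0,\delta_0)$, with $\delta_0\in(0,1)$ small. The term $v^2\sG$ is included to obtain the following inequality.

\begin{lem}\label{lemS}
If $\delta_0$ is small and $|v|<\delta_0$, then $\frac12I\le S\le2I$ and $\re(S\sB)\ge-S$.
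\end{lem}

\begin{proof}
The first claim is clear. The second is equivalent to $\re\big((\sB+I)S^{-1}\big)\ge0$. We have $\re(\sB+I)=\mathrm{diag}(0,4I)$ and
\[
(\sB+I)\sK=\begin{pmatrix}-12iP_3^*P_2&0\\-4iP_2&*\end{pmatrix},\qquad
(\sB+I)\sG=\begin{pmatrix}-12I&*\\ *&*\end{pmatrix}.
\]
The matrix $P_3^*P_2=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ is real symmetric, so the first upper left block has zero real part. Since $|P_2|=\sqrt2$,
\[
\re\la(\sB+I)S^{-1}u,u\ra\ge12v^2|p|^2-(4\sqrt2+C|v|)\,|v||p||q|+(4-C|v|)|q|^2 .
\]
This is nonnegative for small $v$, because $32<4\cdot12\cdot4$.
\end{proof}

\begin{prop}\label{propH}
For $\delta_0$ small, the system \eqref{sys} satisfies Assumption~\ref{ass}.
\end{prop}

\begin{proof}
(H0) is clear. Set $w=Su$ and $\mu=S^{-1}S'u$, so that the variation of $w$ is $S(\dot u+\dot v\mu)$.

\textbf{a)} Let $\cS=\frac12\la Su,u\ra+\frac12v^2$. Smooth inviscid solutions satisfy
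\[
\D_t\cS+\tfrac12\D_x\la\sA w,w\ra+\tfrac12\D_y|w|^2=0 .
\]
The Hessian of $\cS$ is the form
\[
\la S(\dot u+\dot v\mu),\dot u+\dot v\mu\ra+\dot v^2\big(1+\la\sG w,w\ra\big),
\]
which is positive definite. This proves (H1).

\textbf{b)} Linearize at a constant state, with $\eps=1$, and take the Fourier transform. The complexified unknowns are $\dot u$, $\dot{\bar u}$ and $\dot v$. The equations for $(\dot{\bar u},\dot v)$ are conjugate to those for $(\dot u,\dot v)$ at the opposite frequency, so it suffices to study $(\dot u,\dot v)$.

We have $\dot v(t)=e^{-t(\xi^2+\eta^2)}\dot v(0)$, and $Z=S^{1/2}(\dot u+\dot v\mu)$ satisfies
\begin{equation}\label{Z}
\D_tZ+\widetilde MZ=\eta^2\dot v\,S^{1/2}(\sB-I)\mu,
\end{equation}
\[
\widetilde M=iS^{1/2}(\xi\sA+\eta)S^{1/2}+\xi^2+\eta^2S^{1/2}\sB S^{-1/2}.
\]
If $\eta=0$, then $\re\widetilde M=\xi^2$. If $\eta\ne0$, let $z=(v\eta+i\xi)/\eta^2$. Then
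\[
\widetilde M=\xi^2+i\eta+\eta^2\big(M(z)+iH+H'\big),
\]
where $H$ is Hermitian, $|H|\le C|v||z|$ and $|H'|\le C|v|$. By Lemma~\ref{lemM}, $\re(i\Sigma H)=\re(i(\Sigma-I)H)$ is $O(|v|)$, uniformly in $z$. Therefore, for small $\delta_0$,
\[
\re(\Sigma\widetilde M)\ge\big(\xi^2+\tfrac12\eta^2\big)\Sigma .
\]
In both cases $|e^{-t\widetilde M}|\le\sqrt3\,e^{-t(\xi^2+\eta^2)/2}$. Duhamel's formula in \eqref{Z} now gives \eqref{H2}, with $c_0=\frac12$ and with $C_0$ bounded when $u$ is bounded.
\end{proof}

For $d\ge3$ we add to both equations the term $\eps\D_j^2$ in each new variable, with zero flux. This multiplies the exponential in \eqref{H2} by a scalar heat factor, so Assumption~\ref{ass} still holds. Solutions of \eqref{sys} remain solutions. Hence it suffices to prove Theorem~\ref{thinst} for $d=2$.

\section{Viscous instabilities}

\subsection{The trapped wave}

For $k>0$, define
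\[
\phi_k(x)=e^{k(\cos x-1)},\qquad
\Phi_k=\big(\phi_k,\ \sqrt{2k}\,\sin x\;\phi_k,\ 0,0,0\big).
\]
For $k\ge1$ and $|x|\le\pi$,
\begin{equation}\label{gauss}
|x^j\D_x^l\Phi_k|\le C_{j,l}\,k^{(l-j)/2}e^{-ckx^2},\qquad
\|e^{-ckx^2}\|\le C\|\Phi_k\|,\qquad \|\Phi_k\|\approx k^{-1/4}.
\end{equation}
Fix $\delta>0$. For small $\eps$, choose
\begin{equation}\label{param}
\eta=\Big\lfloor\Big(\frac{\delta}{72\eps^2}\Big)^{1/3}\Big\rfloor,\qquad k=\delta\eta,\qquad g=\eps\eta^2 .
\end{equation}
Then $g\approx\eta^{1/2}\approx\eps^{-1/3}$ and $12g=\sqrt{2k}\,(1+O(1/\eta))$. Constants in this section may depend on $\delta$.

\begin{lem}\label{lemq}
Let $\cL_0=\sA\D_x+ik\sin x\;\sK+g\sB$. Then $|(\cL_0+g)\Phi_k|\le Ce^{-ckx^2}$ for $|x|\le\pi$.
\end{lem}

\begin{proof}
Since $q=0$, the $p$ component of $(\cL_0+g)\Phi_k$ vanishes. With $a_\pm=\pm\D_x+k\sin x$, the $q$ component is
\[
\begin{pmatrix}a_+p_1\\a_+p_2-12gp_1\\a_-p_1-12gp_2\end{pmatrix}
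=\begin{pmatrix}0\\ \sqrt{2k}\cos x-12g\\ \sqrt{2k}\,(\sqrt{2k}-12g)\sin x\end{pmatrix}\phi_k .
\]
The bound follows from $\sqrt{2k}-12g=O(k^{-1/2})$ and \eqref{gauss}.
\end{proof}

\subsection{Growth of one mode}

Take $\delta\in(0,\delta_0)$ and $v^\eps=\delta e^{-\eps t}\sin x$, which solves the second equation of \eqref{sys}. The first equation is then linear in $u$, with coefficients independent of $y$. For $u=e^{i\eta(y-t)}V(t,x)$ it reads
\begin{equation}\label{mode}
\D_tV+\cL(t)V=0,\qquad
\cL V=\sA\D_x(SV)+i\eta(S-I)V+g\sB V-\eps\D_x^2V,
\end{equation}
where $S=S(v^\eps(t,x))$.

\begin{prop}\label{propgrow}
There is $t_0>0$ such that for small $\eps$, with the choice \eqref{param}, the solution of \eqref{mode} with data $\Phi_k$ satisfies
\[
\re(V(t),\Phi_k)_{L^2}\ge\tfrac12e^{gt}\|\Phi_k\|^2,\qquad 0\le t\le t_0 .
\]
\end{prop}

\begin{proof}
\textbf{a)} We first show that no solution grows much faster than $e^{gt}$. Take the real part of the scalar product of \eqref{mode} with $SV$. The first two terms of $\cL$ contribute nothing. By Lemma~\ref{lemS}, $\re(\sB V,SV)\ge-(SV,V)$. Moreover,
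\[
\re(\D_x^2V,SV)=-(S\D_xV,\D_xV)+\tfrac12\big((\D_x^2S)V,V\big),
\]
and $\D_tS=O(\eps)$. Thus $\frac d{dt}(SV,V)\le2(g+C\eps)(SV,V)$. The propagator of \eqref{mode} from $t'$ to $t$ therefore has norm at most $2e^{(g+C\eps)(t-t')}$ in $L^2$.

\textbf{b)} Next,
\[
(\cL-\cL_0)\Phi_k=\sA\D_x\big((S-I)\Phi_k\big)+i\eta\big(S-I-\delta\sin x\;\sK\big)\Phi_k-\eps\D_x^2\Phi_k .
\]
For $t\le1$ we have $S-I=O(|x|)$, $\D_xS=O(1)$ and $S-I-\delta\sin x\,\sK=O(x^2+\eps|x|)$. Also $\eps\eta\le1$. By \eqref{gauss} and Lemma~\ref{lemq}, $\|(\cL+g)\Phi_k\|\le C\|\Phi_k\|$.

\textbf{c)} The difference $V-e^{gt}\Phi_k$ vanishes at $t=0$ and solves \eqref{mode} with the source $-e^{gt}(\cL+g)\Phi_k$. By a) and b),
\[
\|V(t)-e^{gt}\Phi_k\|\le C_1t\,e^{gt}\|\Phi_k\|,\qquad t\le1,
\]
with $C_1\ge1$ independent of $\eps$. Take $t_0=1/(2C_1)$.
\end{proof}

In particular, the growth rate allowed by Theorem~\ref{thmax} is attained, up to a constant factor.

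\subsection{Proof of Theorem~\ref{thinst}}

For $\theta>0$, consider the data, independent of $\eps$,
\[
v(0)=\delta\sin x,\qquad
u(0)=\theta\sum_{\eta\ge2}e^{-\sqrt\eta/\log\eta}\,\Phi_{\delta\eta}(x)\,e^{i\eta y}.
\]
On the strip $|\im x|\le\eta^{-1/2}$ we have $|\Phi_{\delta\eta}|\le C\eta^{1/2}$. Cauchy's inequalities give
\begin{equation}\label{cauchy}
\big|\D_x^l\D_y^j(\Phi_{\delta\eta}e^{i\eta y})\big|\le C\,l!\,\eta^{(l+1)/2+j}.
\end{equation}
For $s>2$ and $a\ge0$, $\sum_\eta\eta^ae^{-\sqrt\eta/\log\eta}\le C_s^{a+1}\Gamma(a+1)^s$. Hence
\[
|\D_x^l\D_y^ju(0)|\le\theta\,C^{l+j+1}\,l!^{1+s/2}j!^s,
\]
and $u(0)\in G^s$ because $1+s/2<s$. The data are as small as we wish in $C^\infty$ when $\delta$ and $\theta$ are small.

For every $\eps\ge0$, $v=v^\eps$ and $u$ solves a linear system with analytic coefficients. This system is symmetrizable hyperbolic if $\eps=0$ and parabolic if $\eps>0$. This proves i).

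The Fourier modes in $y$ evolve independently. With $\eta$, $k$, $g$ given by \eqref{param}, Proposition~\ref{propgrow} implies
\[
\big|(u^\eps(t),\Phi_ke^{i\eta y})_{L^2(\TT^2)}\big|\ge\pi\theta\,e^{gt-\sqrt\eta/\log\eta}\,\|\Phi_k\|^2,\qquad t\le t_0 .
\]
By \eqref{cauchy}, the $H^m$ norm of $\Phi_ke^{i\eta y}$ is bounded by a power of $\eta$. Since $g\approx\sqrt\eta\approx\eps^{-1/3}$, we obtain ii). \qed

\section{Upper bounds and Gevrey solutions}

\subsection{Proof of Theorem~\ref{thmax}}

Replace $Z$ by $e^{-\gamma t}Z$ and $L$ by $L+\gamma$. Write $\|\cdot\|_T$ for the norm of $L^2([0,T]\times\TT^d)$, and let
\[
\cN(Z)=\sup_t\|Z\|^2+\gamma\|Z\|_T^2+\eps\|\nabla Z\|_T^2 .
\]

\textbf{a)} Let $L_*$ be obtained from $L$ by freezing the $a_j$ at a point and dropping $b$. By \eqref{H2} and scaling, the propagator of $L_*+\gamma$ at frequency $\xi$ is bounded by $C_0e^{-(\gamma+c_0\eps|\xi|^2)t}$. Duhamel's formula, Young's inequality and Parseval's identity give
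\begin{equation}\label{frozen}
\cN(Z)\le C\|Z(0)\|^2+C\gamma^{-1}\|(L_*+\gamma)Z\|_T^2 .
\end{equation}

\textbf{b)} Let $\ell=\eps^{1/3}$. Choose a partition $\sum\chi_i^2=1$ in $(t,x)$, with boundedly overlapping supports of diameter $O(\ell)$ and with $|\D^\alpha\chi_i|\le C\ell^{-|\alpha|}$ for $|\alpha|\le2$. Let $L_i$ be frozen at a point of the support of $\chi_i$. On this support,
\[
\begin{aligned}
|(L_i+\gamma)(\chi_iZ)-\chi_i(L+\gamma)Z|
&\le C\Big(\ell+\frac\eps\ell\Big)|\nabla Z|+C\Big(\frac1\ell+\frac\eps{\ell^2}\Big)|Z|\\
&\le C\big(\ell|\nabla Z|+\ell^{-1}|Z|\big).
\end{aligned}
\]
Since $\sum\chi_i\nabla\chi_i=0$, we have $\cN(Z)\le\sum\cN(\chi_iZ)$. Applying \eqref{frozen} to each $\chi_iZ$ and summing,
\[
\cN(Z)\le C\|Z(0)\|^2+\frac C\gamma\|(L+\gamma)Z\|_T^2
+\frac C\gamma\Big(\eps^{2/3}\|\nabla Z\|_T^2+\eps^{-2/3}\|Z\|_T^2\Big).
\]
For $\gamma\ge\gamma_0\eps^{-1/3}$ and $\gamma_0\ge1$, the last term is at most $C\gamma_0^{-1}\cN(Z)$. It is absorbed when $\gamma_0$ is large. \qed

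\subsection{Weighted norms}

Let $\kappa=1/s\in[\frac12,1]$, $m=k+2$ and $N=\eps^{-2/3}$. For $0\le\tau\le1$, define
\[
\lambda(\xi)=\min(\la\xi\ra,N)^\kappa,\qquad
E(\xi)=\la\xi\ra^me^{\tau\lambda(\xi)},\qquad
\|W\|_\tau=\|E(D)W\|,
\]
and $\Lambda=\lambda(D)^{1/2}$. For fixed $\eps$ this norm is equivalent to that of $H^m$.

\begin{lem}\label{lemcom}
Uniformly in $\tau$ and $N$, we have $\|aW\|_\tau\le C\|a\|_\tau\|W\|_\tau$ and
\[
\big|([E,a]\D_jW,X)\big|\le C\|a\|_\tau\big(\|EW\|\,\|X\|+\tau\|\Lambda EW\|\,\|\Lambda X\|\big).
\]
\end{lem}

\begin{proof}
The function $\lambda$ is subadditive, and $|\nabla\lambda|\le\lambda/\la\xi\ra$. Hence
\[
E(\xi)\le CE(\xi-\zeta)e^{\tau\lambda(\zeta)}+CE(\zeta)e^{\tau\lambda(\xi-\zeta)}.
\]
If $|\xi-\zeta|\le\la\zeta\ra/2$, the mean value theorem gives
\[
|E(\xi)-E(\zeta)|\,|\zeta|\le C|\xi-\zeta|e^{\tau\lambda(\xi-\zeta)}\big(1+\tau\lambda(\xi)^{1/2}\lambda(\zeta)^{1/2}\big)E(\zeta).
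\]
Otherwise the left side is at most $CE(\xi-\zeta)|\zeta|e^{\tau\lambda(\zeta)}$. Both estimates of the lemma now follow from Young's inequality, since $\sum\la\xi\ra e^{\tau\lambda}|\hat a(\xi)|\le C\|a\|_\tau$ for $m>\frac d2+1$.
\end{proof}

\begin{lem}\label{lemcomp}
There are $\tau_0\in(0,1]$ and $r,C>0$, independent of $N$ and $t$, such that for $\tau\le\tau_0$ and $\|W\|_\tau\le r$, the function $U^0+W$ takes values in a fixed compact subset of $\cU$ and
\[
\sum_{|\alpha|\le2}\|\D^\alpha U^0\|_\tau+\|A_j(U^0)\|_\tau\le C,\qquad
\|A_j(U^0+W)-A_j(U^0)\|_\tau\le C\|W\|_\tau .
\]
\end{lem}

\begin{proof}
The $A_j$ extend holomorphically to a complex neighborhood of the range of $U^0$. Composition with analytic functions preserves $G^s$. Thus $U^0(t)$ and the functions $A_j(U^0(t)+\zeta)$, for $\zeta$ in a small polydisc of radius $r_0$, have Fourier coefficients $O(e^{-c\la\xi\ra^\kappa})$, uniformly. Take $\tau_0<c$. By Cauchy's formula, the Taylor coefficient of order $\alpha$ in $\zeta$ has norm at most $Cr_0^{-|\alpha|}$. For small $r$ the Taylor series in $W$ converges, by the product estimate of Lemma~\ref{lemcom}.
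\end{proof}

\subsection{Proof of Theorem~\ref{thgev}}

\textbf{a)} \emph{An approximate solution.} Let $\Pi$ be the projector on the frequencies $|\xi|\le N$. Let $U^a$ solve
\[
\D_tU^a+\sum\D_jf_j(U^a)=\eps B(\D)\Pi U^a,\qquad U^a(0)=U^0(0).
\]
This is a symmetrizable hyperbolic system with a smoothing linear source. Its smooth solution continues as long as it is bounded in $H^m$, with values in a compact subset of $\cU$.

Let $W=U^a-U^0$ and $V=EW$, with a decreasing function $\tau(t)\le\tau_0$. Then
\[
\begin{aligned}
\D_tV+|\tau'|\Lambda^2V+\sum A_j(U^a)\D_jV={}&\eps B(\D)\Pi V+\eps EB(\D)\Pi U^0
-\sum[E,A_j(U^a)]\D_jW\\
&-\sum E\big((A_j(U^a)-A_j(U^0))\D_jU^0\big).
\end{aligned}
\]
As long as $\|W\|_\tau\le r$, the symmetrizer $\Sigma=\cS''(U^a)$ is bounded in $H^m$ and uniformly Lipschitz in $(t,x)$. The symbol of $\Lambda$ has Lipschitz constant at most $1$, so $[\Lambda,\Sigma]$ is uniformly bounded on $L^2$. Therefore
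\[
(\Lambda^2V,\Sigma V)\ge c\|\Lambda V\|^2-C\|V\|^2,\qquad \|\Lambda\Sigma V\|\le C\|\Lambda V\| .
\]
For $|\xi|\le N$ we have $\eps|\xi|^2\le\sigma\lambda(\xi)$, where $\sigma=\eps N^{2-\kappa}=\eps^{(2\kappa-1)/3}$. Take the scalar product of the equation with $\Sigma V$, and use Lemmas~\ref{lemcom} and~\ref{lemcomp}. This gives
\begin{equation}\label{gevest}
\frac d{dt}(\Sigma V,V)+\big(c|\tau'|-C\tau-C\sigma\big)\|\Lambda V\|^2\le C(1+|\tau'|)\|V\|^2+C\eps^2 ,
\end{equation}
with constants independent of $\eps$ and of the choice of $\tau(t)$.

If $s<2$, then $\sigma\to0$; take $\tau=\tau_0e^{-Mt}$ with $M$ large, and $T'=T$. If $s=2$, then $\sigma=1$; take $\tau=\tau_0-Mt$ with $M$ large, and $T'\le\min(T,\tau_0/2M)$. In both cases the coefficient of $\|\Lambda V\|^2$ in \eqref{gevest} is nonnegative on $[0,T']$ for small $\eps$. By Gronwall's lemma and continuation, $U^a$ exists on $[0,T']$ and $\|W\|_\tau\le C\eps$.

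Thus $U^a$ solves \eqref{visc} up to the error $R=-\eps B(\D)(I-\Pi)U^a$. Since $\lambda=N^\kappa$ for $|\xi|>N$,
\begin{equation}\label{res}
\|R\|_{H^k}\le Ce^{-\tau(T')N^\kappa}\|U^a\|_\tau\le C\exp\big(-\tau(T')\eps^{-2\kappa/3}\big).
\end{equation}

\textbf{b)} \emph{The exact solution.} The semilinear parabolic system \eqref{visc} has a local smooth solution $U^\eps=U^a+Z$, with $Z(0)=0$. It continues as long as $\|Z\|_{H^k}\le\eps$. We have
\[
\D_tZ+\sum\D_j\big(A_j(U^a)Z\big)-\eps B(\D)Z=-R-\sum\D_jQ_j ,
\]
where $Q_j$ is the quadratic Taylor remainder of $f_j$. While $\|Z\|_{H^k}\le\eps$, Moser's inequalities give $\|Q_j\|_{H^{k+1}}\le C\eps\|Z\|_{H^{k+1}}$.

Let $L$ have coefficients $a_j=A_j(U^a)$ and $b=0$. These are bounded in $H^{k+2}$, so for $|\alpha|\le k$,
\[
\|L\D^\alpha Z\|\le\|R\|_{H^k}+C\|Z\|_{H^k}+C\eps\|\nabla Z\|_{H^k}.
\]
The hypotheses of Theorem~\ref{thmax} hold uniformly in $\eps$. Apply \eqref{max} to each $\D^\alpha Z$, with $\gamma=\gamma_0\eps^{-1/3}$. For small $\eps$ the last two terms are absorbed, and \eqref{res} yields
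\[
\|Z(t)\|_{H^k}\le C\exp\big(\gamma_0T'\eps^{-1/3}-\tau(T')\eps^{-2\kappa/3}\big).
\]
If $s<2$, then $2\kappa/3>1/3$. If $s=2$, decrease $T'$ so that $\gamma_0T'<\tau_0/2\le\tau(T')$. In both cases the right side is less than $\eps/2$ for small $\eps$. Hence $U^\eps$ exists on $[0,T']$, and $\|U^\eps-U^0\|_{H^k}\le C\eps$. \qed

\section{Application to difference schemes}

Consider on $\TT^2$ the symmetric hyperbolic system
\[
\D_tu+\sA\D_xu+\sin x\;\sK\,\D_yu=0 .
\]
Take a square grid of mesh $h\in\{2\pi/J:J\in\mathbb N\}$ and a time step $\Delta t=\nu h$. Let $D_x,D_y$ be the centered difference quotients and $\Delta_x,\Delta_y$ the three point second difference quotients. The scheme is $u^{l+1}=\cQ_hu^l$, with
\[
\cQ_h=I-\Delta t\big(\sA D_x+\sin x\;\sK D_y\big)+h\,\Delta t\big(\Delta_x+(\sB+\sin^2x)\Delta_y\big).
\]
It is accurate of order one. Let $\cQ(x,\theta)$, $\theta\in[-\pi,\pi]^2$, be its amplification matrix.

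\begin{theo}\label{thnum}
Fix $\nu>0$ small enough. Then there are $c,t_0>0$ such that:

i) $|\cQ(x,\theta)^l|\le\sqrt3\,(1-c|\theta|^2)^l$ for all $x$, $\theta$ and $l$. Thus the scheme is dissipative of order two and uniformly stable for frozen coefficients.

ii) $\|\cQ_h^l\|_{\ell^2\to\ell^2}\ge\frac12\exp(c\,l\Delta t\,h^{-1/3})$ for small $h$ and $l\Delta t\le t_0$.

iii) There are $C^\infty$ data for which the numerical solution at the step $l=\lfloor t_0/\Delta t\rfloor$ is unbounded in $\ell^2$ as $h\to0$.
\end{theo}

\begin{proof}
\textbf{a)} Let $\omega_j=2-2\cos\theta_j$ and $\omega=\omega_1+\omega_2\approx|\theta|^2$. Then $\cQ=I-\nu\widehat M$, where for $\omega_2\ne0$
\[
\widehat M=\omega_1+\omega_2\sin^2x+\omega_2M(z),\qquad z=\frac{\sin x\sin\theta_2+i\sin\theta_1}{\omega_2}.
\]
Take $\Sigma$ from Lemma~\ref{lemM}, or $\Sigma=I$ if $\omega_2=0$. Then $\re(\Sigma\widehat M)\ge\omega\Sigma$. Since $\sin^2\theta_j\le\omega_j\le4$, we also have $|\widehat M|^2\le C\omega$. For small $\nu$ it follows that $\cQ^*\Sigma\cQ\le(1-\nu\omega)\Sigma$, which gives i).

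\textbf{b)} Use \eqref{param} with $\delta=1$ and $\eps=h$, so that $k=\eta$. On functions $e^{i\eta y}V(x)$, the scheme acts as $I-\Delta t\,\cL_h$, with
\[
\cL_h=\sA D_x+i\tilde\eta\sin x\;\sK+\tilde g(\sB+\sin^2x)-h\Delta_x ,
\]
\[
\tilde\eta=\frac{\sin\eta h}h=\eta+O(1),\qquad
\tilde g=\frac{2-2\cos\eta h}h=g+O(h^{1/3}).
\]
Let $D_+$ be the forward difference quotient and $\mathcal D=h\|D_+V\|^2+\tilde g\|\sin x\,V\|^2$. Since $\re\sB\ge-I$ and $h\tilde\eta^2\le\tilde g$,
\[
\re(\cL_hV,V)\ge\mathcal D-\tilde g\|V\|^2,\qquad
h\|\cL_hV\|^2\le C\big(\mathcal D+h\tilde g^2\|V\|^2\big).
\]
Moreover $h\tilde g^2\to0$. Expanding $\|(I-\Delta t\cL_h)V\|^2$, we find for small $\nu$ that
\[
\|I-\Delta t\,\cL_h\|\le1+(\tilde g+C)\Delta t .
\]

\textbf{c)} By Taylor's formula and \eqref{gauss}, each of the quantities
\[
(D_x-\D_x)\Phi_k,\qquad h\Delta_x\Phi_k,\qquad \tilde g\sin^2x\;\Phi_k,\qquad (\tilde\eta-\eta)\Phi_k,\qquad (\tilde g-g)\Phi_k
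\]
is $O(e^{-ckx^2})$. Since $h\ll k^{-1/2}$, the norm estimates in \eqref{gauss} also hold on the grid. With Lemma~\ref{lemq} we obtain $\|(\cL_h+\tilde g)\Phi_k\|\le C\|\Phi_k\|$. By b) and the discrete Duhamel formula, for $l\Delta t\le1$,
\[
\|(I-\Delta t\cL_h)^l\Phi_k-(1+\tilde g\Delta t)^l\Phi_k\|\le C\,l\Delta t\,(1+\tilde g\Delta t)^l\|\Phi_k\| .
\]
Taking $t_0$ small gives ii).

\textbf{d)} By \eqref{cauchy}, each $C^m$ norm of $\Phi_ke^{i\eta y}$ is bounded by a power of $1/h$. By c), the corresponding numerical solution at the step $\lfloor t_0/\Delta t\rfloor$ has norm larger than every such power. Hence the linear maps sending $C^\infty$ data to this numerical solution are not equicontinuous, and iii) follows from the Banach--Steinhaus theorem.
\end{proof}

\begin{rem}
The scheme satisfies all the hypotheses of Kreiss' theorem \cite{Kr} with $r=1$, except that $\sB$ is not Hermitian. Thus the Hermitian hypothesis cannot be replaced by uniform stability for frozen coefficients.
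\end{rem}

\begin{thebibliography}{GMWZ}

\bibitem[Gr]{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000), 1067--1091.

\bibitem[GMWZ]{GMWZ} O. Gu\`es, G. M\'etivier, M. Williams, K. Zumbrun, \emph{Viscous boundary value problems for symmetric systems with variable multiplicities}, J. Differential Equations 244 (2008), 309--387; arXiv:math/0607065.

\bibitem[Kaj]{Kaj} K. Kajitani, \emph{The Cauchy problem for uniformly diagonalizable hyperbolic systems in Gevrey classes}, in Hyperbolic Equations and Related Topics, Academic Press, 1986.

\bibitem[Kaw]{Kaw} S. Kawashima, \emph{Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics}, Thesis, Kyoto University, 1983.

\bibitem[Kr]{Kr} H.-O. Kreiss, \emph{On difference approximations of the dissipative type for hyperbolic differential equations}, Comm. Pure Appl. Math. 17 (1964), 335--353.

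\bibitem[KOR]{KOR} H.-O. Kreiss, O. Ortiz, O. Reula, \emph{Stability of quasi-linear hyperbolic dissipative systems}, J. Differential Equations 142 (1998), 78--96; arXiv:funct-an/9703003.

\bibitem[LN]{LN} P. D. Lax, L. Nirenberg, \emph{On stability for difference schemes: a sharp form of G\aa rding's inequality}, Comm. Pure Appl. Math. 19 (1966), 473--492.

\bibitem[LO]{LO} C. D. Levermore, M. Oliver, \emph{Analyticity of solutions for a generalized Euler equation}, J. Differential Equations 133 (1997), 321--339.

\bibitem[MP]{MP} A. Majda, R. Pego, \emph{Stable viscosity matrices for systems of conservation laws}, J. Differential Equations 56 (1985), 229--262.

\bibitem[Me1]{Me1} G. M\'etivier, \emph{$L^2$ well-posed Cauchy problems and symmetrizability of first order systems}, J. \'Ec. polytech. Math. 1 (2014), 39--70.

\bibitem[Me2]{Me2} G. M\'etivier, \emph{On the $L^2$ well posedness of hyperbolic initial boundary value problems}, Ann. Inst. Fourier 67 (2017), 1809--1863.

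\bibitem[MZ]{MZ} G. M\'etivier, K. Zumbrun, \emph{Large viscous boundary layers for noncharacteristic nonlinear hyperbolic problems}, Mem. Amer. Math. Soc. 175 (2005), no. 826.

\bibitem[Pa]{Pa} B. Parlett, \emph{Accuracy and dissipation in difference schemes}, Comm. Pure Appl. Math. 19 (1966), 111--123.

\bibitem[RM]{RM} R. D. Richtmyer, K. W. Morton, \emph{Difference Methods for Initial-Value Problems}, 2nd ed., Interscience, 1967.

\bibitem[RZ]{RZ} L. M. Rodrigues, K. Zumbrun, \emph{Linear damping estimates for periodic roll wave solutions of the inviscid Saint-Venant equations and related systems of hyperbolic balance laws}, arXiv:2504.12804.

\bibitem[Sr]{Sr} M. Sroczinski, \emph{Global existence and asymptotic decay for small solutions of general quasilinear hyperbolic balance laws}, arXiv:2510.09318.

\bibitem[St]{St} G. Strang, \emph{Necessary and insufficient conditions for well-posed Cauchy problems}, J. Differential Equations 2 (1966), 107--114.

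\end{thebibliography}
\end{document}
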